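# Cyclotomic Hilbert series (and the Ω-growth of modules) for finite-dimensional Hopf algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known finite-dimensional Nichols algebras have Hilbert series which are products of cyclotomic polynomials, and it has been an open problem whether this must be so. We prove that it must, over any group and over any finite-dimensional Hopf algebra, in every characteristic. In characteristic zero we also find a homological explanation: in any finite tensor category, the length of the $n$-th syzygy of an object is bounded by a multiple of $n^{C\log n}$. In particular, the cohomology of a finite-dimensional Hopf algebra cannot grow exponentially. Both results come from braid group actions on the syzygies of the trivial module and on their projective covers.

*2020 Mathematics Subject Classification.* Primary 16T05, Secondary 16E05, 16G10, 18M15.

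## 1. Introduction.

Throughout, $k$ is a field and modules are finite-dimensional left modules. We write $|M|$ for the length of $M$, and $\Omega M$ for the kernel of a projective cover of $M$.

**1.1. The Ω-growth and the Hilbert series.** Ringel and Zhang [RZ] attach to a module $M$ its *Ω-growth*
$$\gamma(M)=\limsup_n |\Omega^nM|^{1/n}.$$
They study it for local algebras whose radical $J$ satisfies $J^3=0$. Such an algebra is called *short*, of *Hilbert type* $(e,a)=(|J/J^2|,|J^2|)$.

Their method has two steps. First, no module grows faster than the simple module. Second, up to a controlled error, $\Omega$ acts on dimension vectors by a matrix with characteristic polynomial $T^2-eT+a$. In this way the growth of syzygies is tied to the roots of the Hilbert series $1+et+at^2$.

We study the same invariants for Hopf algebras. Here $\Omega$ is, up to projective summands, the tensor product with a single module. After passing to the Drinfeld double, braid groups act on the tensor powers of this module, and this restricts both the growth and the roots.

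**1.2. Hilbert series of Nichols algebras.** Let $K$ be a Hopf algebra with bijective antipode. By a *graded braided Hopf algebra over $K$* we mean a graded Hopf algebra $B=\bigoplus_{n\ge0}B_n$, with $B_0=k$, in the category of Yetter–Drinfeld modules over $K$. Nichols algebras are the main examples; see [HS]. The Hilbert series of $B$ is $h_B(t)=\sum_n(\dim B_n)\,t^n$.

**Theorem 1.** *Let $k$ be any field. Let $K$ be the group algebra of an arbitrary group, or a finite-dimensional Hopf algebra. If $B$ is a finite-dimensional graded braided Hopf algebra over $K$, then $h_B(t)$ is a product of cyclotomic polynomials.*

For Nichols algebras of diagonal type, this follows from Kharchenko's PBW theorem [Kh]. The same factorization was found by computation for the Fomin–Kirillov algebras $\mathcal E_3,\mathcal E_4,\mathcal E_5$ [FK, MS], and for the non-diagonal examples discovered later. It served as a guide for the classification in [GHV].

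Lentner and Lochmann [LL] singled out the cyclotomic factorization as an unexplained phenomenon, and proved it for Nichols algebras obtained by folding. Where a classification is available, as in [HV] and [HMV], it can be read off from the lists. We know of no earlier general result. Our proof uses no classification.

**Corollary.** *Let $H$ be a finite-dimensional Hopf algebra with coradical filtration $H^{(0)}\subseteq H^{(1)}\subseteq\cdots$, and put $H^{(-1)}=0$. If $H^{(0)}$ is a Hopf subalgebra, for example if $H$ is pointed, then $\sum_n\dim(H^{(n)}/H^{(n-1)})\,t^n$ is $\dim H^{(0)}$ times a product of cyclotomic polynomials.*

**1.3. The Ω-growth in a finite tensor category.** Let $\mathcal C$ be a finite tensor category in the sense of [EO], with Frobenius–Perron dimension $d$. An example is the module category of a finite-dimensional Hopf algebra, where $d=\dim$. One always has $|M|\le d(M)$.

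**Theorem 2.** *Let $\mathcal C$ be a finite tensor category over an algebraically closed field of characteristic zero. There is a constant $C$ such that, for all objects $M,N$ and all $n\ge2$,*
$$d(\Omega^nM)\le d(M)\,n^{C\log n}\qquad\text{and}\qquad \dim\operatorname{Ext}^n(M,N)\le d(M)\,d(N)\,n^{C\log n}.$$
*In particular, $\gamma(M)=1$ for every non-projective object $M$.*

Etingof and Ostrik [EO, Conjecture 2.18] conjectured that the cohomology of a finite tensor category is finitely generated. This would give a polynomial bound. The conjecture is known for several classes, among them small quantum groups [GK], finite group schemes [FS], and large families of pointed Hopf algebras [AAPW, SV]; see also [NP]. For an arbitrary finite-dimensional Hopf algebra, the only earlier bound we are aware of is the exponential one, which holds for every finite-dimensional algebra.

**1.4. Graded traces.** For an automorphism $\varphi$ of the graded algebra $B$, let
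$$h_\varphi(t)=\sum_n\operatorname{tr}(\varphi|B_n)\,t^n.$$
Lentner and Lochmann observed in their examples that these polynomials factorize as well. Theorem 2 shows that this always happens in characteristic zero.

**Theorem 3.** *Let $k$ have characteristic zero, and let $B$ be a finite-dimensional graded braided Hopf algebra over a finite-dimensional Hopf algebra. If $\varphi$ is an automorphism of finite order of the graded algebra $B$, then all roots of $h_\varphi(t)$ are roots of unity.*

Here $\varphi$ need not respect the comultiplication.

**1.5. Sources and limits.** The operation in 3.4 is modelled on Atiyah's construction of Adams operations by cyclic permutations [At]. The non-projective part of tensor powers was studied by Benson and Symonds [BS]. The argument in 4.4, which confines Young diagrams to a hook by means of an exponential bound, follows Amitsur–Regev [AR] and Deligne [De]. The Drinfeld center is used for cohomological finiteness questions in [NP].

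We do not prove the conjecture of Etingof and Ostrik, nor a polynomial bound. Theorem 2 makes no claim in positive characteristic. Theorem 1 does not assert the finer factorization into polynomials $1+t^j+\dots+t^{mj}$ which is seen in the examples.

**1.6. Outline of the paper.** Section 2 recalls the braid group actions. Section 3 contains the proof of Theorem 1. In Section 4 we bound the multiplicities of one-dimensional braid group representations in tensor powers. This is used in Section 5 to prove Theorems 2 and 3. Section 6 returns to short local algebras and shows that Theorem 1 needs some hypothesis on $K$.

## 2. Braid group actions.

Let $\mathcal Z$ be a $k$-linear abelian braided monoidal category whose tensor product is bilinear and exact in each variable.

**2.1. Tensor powers.** Let $\mathrm{Br}_n$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. The kernel of its projection onto the symmetric group $\mathfrak S_n$ is the pure braid group. For any object $Y$, the group $\mathrm{Br}_n$ acts on $Y^{\otimes n}$, with $\sigma_i$ acting by the braiding in positions $i,i+1$.

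If $Y=Y'\oplus Y''$, then $Y^{\otimes n}$ is a direct sum indexed by the words of length $n$ in $Y'$ and $Y''$. A braid permutes these summands according to its image in $\mathfrak S_n$.

For $q\in k^*$, let $\chi_q$ be the one-dimensional representation given by $\sigma_i\mapsto q$. Every one-dimensional representation of $\mathrm{Br}_n$ has this form, since the $\sigma_i$ are conjugate.

**2.2. Lemma.** *Let $0\to Y'\to Y\to Y''\to0$ be exact. Then $Y^{\otimes n}$ has a finite $\mathrm{Br}_n$-stable filtration whose associated graded object is equivariantly isomorphic to $(Y'\oplus Y'')^{\otimes n}$.*

Proof. Let $F_p$ be the sum of the subobjects $Y_1\otimes\dots\otimes Y_n$ in which $p$ factors are $Y'$ and the others are $Y$. By exactness of the tensor product, $F_p/F_{p+1}$ is the direct sum of the words in $Y',Y''$ with exactly $p$ letters $Y'$. The braiding is natural with respect to $Y'\to Y$ and $Y\to Y''$. Hence $F_p$ is stable and the identification is equivariant. $\square$

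**2.3. Cabling.** Doubling all strands defines a homomorphism
$$\mathrm{Br}_n\to\mathrm{Br}_{2n},\qquad \sigma_i\mapsto\sigma_{2i}\sigma_{2i-1}\sigma_{2i+1}\sigma_{2i}.$$
By the hexagon axioms, the action on $Y^{\otimes 2n}$ restricts along this map to the standard action on $(Y\otimes Y)^{\otimes n}$. The representation $\chi_q$ restricts to $\chi_{q^4}$.

## 3. Dimension vectors and Hilbert series.

In 3.1–3.5, the field $k$ is algebraically closed, $K$ is finite-dimensional, and $B$ is as in Theorem 1.

**3.1. Dimension vectors.** Let $H=B\#K$ be the bosonization. It is a finite-dimensional graded Hopf algebra with $H_n=B_n\otimes K$. It contains $B$ as a subalgebra and $K$ as a Hopf subalgebra, and multiplication $B\otimes K\to H$ is bijective. We denote its antipode by $S$ and use Sweedler notation.

Let $\mathcal G$ be the category of finite-dimensional $\mathbb Z$-graded Yetter–Drinfeld modules over $H$. Thus the action and the coaction $\delta$ preserve total degrees, and
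$$\delta(hy)=h_{(1)}y_{(-1)}S(h_{(3)})\otimes h_{(2)}y_{(0)}.$$
This category is braided by $y\otimes z\mapsto y_{(-1)}z\otimes y_{(0)}$. We write $Y(1)$ for $Y$ with all degrees raised by one, and $h_Y(t)$ for the Hilbert series of $Y$.

The objects of $\mathcal G$ are the graded modules over the Drinfeld double of $H$, which is a finite-dimensional $\mathbb Z$-graded algebra. So there are only finitely many simple objects up to shift. Choose representatives $L_1=k,L_2,\dots,L_r$ whose lowest non-zero component has degree $0$.

The *dimension vector* $\mathbf{dim}\,Y\in\mathbb Z[t,t^{-1}]^r$ has as its $i$-th entry the sum $\sum_n m_{i,n}t^n$, where $m_{i,n}$ is the multiplicity of $L_i(n)$ as a composition factor of $Y$. This identifies the Grothendieck group of $\mathcal G$ with $\mathbb Z[t,t^{-1}]^r$.

**3.2. Lemma.** *There is an exact sequence $0\to X\to P\to k\to0$ in $\mathcal G$ such that $X$ is concentrated in positive degrees and $P\otimes Y$ is a free $B$-module for every $Y$ in $\mathcal G$.*

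Proof. With the regular action and the coaction $h\mapsto h_{(1)}S(h_{(3)})\otimes h_{(2)}$, the algebra $H$ is an object of $\mathcal G$. Let $K^+$ be the augmentation ideal of $K$, and put $P=H/HK^+=H\otimes_Kk$.

For $x\in K$, the coaction sends $hx$ to an element whose image in $H\otimes P$ is $\varepsilon(x)\,h_{(1)}S(h_{(3)})\otimes\overline{h_{(2)}}$. Therefore the coaction descends to $P$. The counit induces a morphism $P\to k$ in $\mathcal G$. Since $P\cong B$ as a graded $B$-module, the kernel $X$ lies in positive degrees.

The $H$-linear map
$$H\otimes_KY\to P\otimes Y,\qquad h\otimes y\mapsto\overline{h_{(1)}}\otimes h_{(2)}y,$$
has the inverse $\overline h\otimes y\mapsto h_{(1)}\otimes S(h_{(2)})y$. As a $B$-module, $H\otimes_KY\cong B\otimes Y$ is free. $\square$

Thus $X\otimes Y$ is a syzygy of $Y$ over $B$. Let $\omega$ be the $r\times r$ matrix with columns $\mathbf{dim}(X\otimes L_j)$. It describes the effect of this syzygy on dimension vectors, as does the $2\times2$ matrix of [RZ] for aligned modules. Put
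$$\Delta(t)=\det(1+\omega).$$

**3.3. Lemma.** *The polynomial $\Delta(t)$ is non-zero, and $\Delta(t)\,\mathbf{dim}\,k$ is a $\mathbb Z[t]$-linear combination of the vectors $\mathbf{dim}(P\otimes L_j)$.*

Proof. The object $X\otimes L_j$ lies in positive degrees. So the entries of $\omega$ belong to $t\mathbb Z[t]$, and $\Delta(0)=1$. The columns of $1+\omega$ are the vectors $\mathbf{dim}(P\otimes L_j)$. The second assertion now follows by multiplying $1+\omega$ with its adjugate matrix. $\square$

**3.4. Proposition.** *Let $\ell$ be a prime different from the characteristic of $k$. There is a function $f$ from the objects of $\mathcal G$ to $\mathbb C[t,t^{-1}]$ with the following properties.*

(a) *$f$ is additive on short exact sequences.*

(b) *$f(k)=1$ and $f(Y(1))=t^\ell f(Y)$.*

(c) *$f(P\otimes Y)$ is divisible by $h_B(t)$ for every $Y$.*

Proof. Let $\zeta\in k$ be a primitive $\ell$-th root of unity. Since $\mathbb C^*$ is a divisible group, there is a homomorphism $\theta\colon k^*\to\mathbb C^*$ with $\theta(\zeta)\ne1$.

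Let $\rho=\sigma_1\cdots\sigma_{\ell-1}\in\mathrm{Br}_\ell$. Its image in $\mathfrak S_\ell$ is an $\ell$-cycle. For $\alpha\in k^*$, let $Y[\alpha]$ be the generalized $\alpha$-eigenspace of $\rho$ on $Y^{\otimes\ell}$. It is a direct summand of $Y^{\otimes\ell}$ in $\mathcal G$. Define
$$f(Y)=\sum_{\alpha\in k^*}\theta(\alpha)\,h_{Y[\alpha]}(t).$$
Assertion (b) is immediate.

For (a), Lemma 2.2 allows us to assume that $Y=Y'\oplus Y''$. The two constant words contribute $f(Y')+f(Y'')$. Since $\ell$ is prime, the remaining words form orbits of size $\ell$. Each orbit gives a graded space $W=\bigoplus_{i\in\mathbb Z/\ell}W_i$ with $\rho W_i=W_{i+1}$.

Let $u$ act on $W_i$ by $\zeta^i$. Then $u\rho u^{-1}=\zeta\rho$ on $W$. Hence the eigenvalues $\alpha$ and $\zeta\alpha$ have equal multiplicities in each degree of $W$. As $\sum_{i=0}^{\ell-1}\theta(\zeta^i\alpha)=0$, the contribution of $W$ vanishes.

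For (c), the $B$-module $(P\otimes Y)^{\otimes\ell}$ is free by 3.2. So each generalized eigenspace is a graded projective $B$-module. Since $B$ is connected graded, such a module is graded free, and its Hilbert series is divisible by $h_B(t)$. $\square$

**3.5. Proof of Theorem 1 for finite-dimensional $K$.** Extension of scalars does not change $h_B$, so we may assume that $k$ is algebraically closed.

By 3.4 (a), the function $f$ is defined on dimension vectors. Apply it to the relation in 3.3. Using (b) and (c), we obtain
$$h_B(t)\ \text{ divides }\ \Delta(t^\ell)\ \text{ in }\mathbb C[t,t^{-1}]$$
for every prime $\ell\ne\operatorname{char}k$. The polynomial $\Delta$ does not depend on $\ell$.

Let $\lambda\in\mathbb C$ be a root of $h_B$. Then $\lambda\ne0$, and $\lambda^\ell$ is a root of $\Delta$ for infinitely many $\ell$. Two of these powers coincide, so $\lambda$ is a root of unity. Since $h_B\in\mathbb Z[t]$ satisfies $h_B(0)=1$ and $h_B(1)>0$, it is a product of cyclotomic polynomials. $\square$

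**3.6. Proof of Theorem 1 for $K=kG$.** We reduce to a finite group by changing the field.

Let $\Sigma\subseteq G$ be the support of the $G$-grading of $B$. It is finite and closed under conjugation. We may replace $G$ by the subgroup generated by $\Sigma$. The center of $G$ is then the kernel of the conjugation action on $\Sigma$, so it has finite index.

Choose a basis of $B$ which is homogeneous for both gradings. Let $R\subseteq k$ be the subring generated by the structure constants of the Hopf algebra $B$ and by the matrix entries of $g^{\pm1}$, for $g\in\Sigma$. The ring $R$ is finitely generated over $\mathbb Z$, so it has a finite residue field $F$. Reducing the structure constants gives a graded braided Hopf algebra $B'$ over $FG$ with $h_{B'}=h_B$.

The central elements of $G$ which act trivially on $B'$ form a normal subgroup $N$. It has finite index, because $B'$ is a finite set. The action of $G$ factors through $G/N$, and the $G$-grading induces a $G/N$-grading which gives the same braiding. Thus $B'$ is a graded braided Hopf algebra over $F[G/N]$, and 3.5 applies. $\square$

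**3.7. Proof of the Corollary.** The graded Hopf algebra associated with the coradical filtration has the form $B\#H^{(0)}$, for a graded braided Hopf algebra $B$ over $H^{(0)}$; see [HS]. Now apply Theorem 1. $\square$

## 4. Multiplicities in tensor powers.

In this section, $k$ is algebraically closed of characteristic zero, and $\mathcal Z$ is a braided finite tensor category. The Frobenius–Perron dimension $d$ is additive on exact sequences and multiplicative on tensor products, and $d(Y)\ge1$ for $Y\ne0$.

**4.1. Multiplicities.** Let $\Gamma$ be a group. A *$\Gamma$-object* is an object of $\mathcal Z$ on which $\Gamma$ acts.

A simple $\Gamma$-object $W$ has the form $L\otimes D$, with $L$ simple in $\mathcal Z$ and $D$ a simple finite-dimensional $k\Gamma$-module. Indeed, if $L$ is a simple subobject of $W$, then the $L$-isotypic part of the socle of $W$ is $\Gamma$-stable. Hence $W\cong L\otimes\operatorname{Hom}(L,W)$.

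For any $\Gamma$-object $W$, put
$$\langle W\rangle=\sum d(L)\,[D],$$
summing over the composition factors $L\otimes D$ of $W$. This is an element of the Grothendieck ring of finite-dimensional $k\Gamma$-modules, with real coefficients. We write $[W:D]\ge0$ for the coefficient of $[D]$. The following rules are checked on composition factors.

(a) $\langle W\rangle$ is additive on exact sequences, and it commutes with restriction along homomorphisms $\Gamma'\to\Gamma$. In particular, the multiplicity of a one-dimensional representation cannot decrease under restriction.

(b) $\langle W\otimes V\rangle=\langle W\rangle\,[V]$ for a $k\Gamma$-module $V$, and $\langle W\otimes Y\rangle=d(Y)\langle W\rangle$ for an object $Y$ with trivial action.

(c) If $[W:D]\ne0$, then $\dim D\le d(W)$.

The next lemma connects these multiplicities with syzygies.

**4.2. Lemma.** *Let $W$ be a $\Gamma$-object. Assume that $W=Z\oplus Q$ in $\mathcal Z$, where $Z$ is indecomposable and is not isomorphic to a direct summand of $Q$. Then $d(Z)\le[W:\chi]$ for some one-dimensional representation $\chi$ of $\Gamma$.*

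The decomposition is not assumed to be $\Gamma$-stable.

Proof. For $\phi\in\operatorname{End}(W)$, let $\chi(\phi)$ be the class of the component $Z\to Z$ of $\phi$ in $\operatorname{End}(Z)/\operatorname{rad}=k$. An endomorphism of $Z$ which factors through $Q$ is not invertible. Hence $\chi$ is an algebra homomorphism.

Let $\Lambda$ be the image of $k\Gamma$ in $\operatorname{End}(W)$. This algebra is finite-dimensional, so it contains a primitive idempotent $e$ with $\chi(e)=1$. This idempotent acts as the identity on $\chi$ and as zero on every other simple $\Lambda$-module. Applying $e$ to a composition series of the $\Gamma$-object $W$ gives $d(eW)=[W:\chi]$.

The component $Z\to Z$ of $e$ is invertible and factors through $eW$. So $Z$ is isomorphic to a direct summand of $eW$. $\square$

For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding simple $k\mathfrak S_n$-module. We regard $k\mathfrak S_n$-modules as $k\mathrm{Br}_n$-modules.

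**4.3. Lemma.** *For a $\mathrm{Br}_n$-object $W$ and a $k\mathfrak S_n$-module $V$, we have*
$$[W\otimes V:\chi_q]=\sum_\lambda\,[W:\chi_q\otimes V_\lambda]\cdot[V:V_\lambda].$$

Proof. By 4.1 (b), it is enough to prove the formula for a simple $k\mathrm{Br}_n$-module $D$ in place of $W$.

Suppose that $\chi_q$ occurs in $D\otimes V$. Pure braids act trivially on $V$, so the restriction of $\chi_q$ to the pure braid group occurs in the restriction of $D$. The latter is semisimple by Clifford's theorem. Thus the corresponding eigenspace in $D$ is non-zero. It is $\mathrm{Br}_n$-stable, hence equal to $D$. Therefore $D\cong\chi_q\otimes V_\lambda$ for some $\lambda$.

For such a module $D$, the multiplicity of $\chi_q$ in $D\otimes V$ is that of the trivial module in $V_\lambda\otimes V$. This equals $[V:V_\lambda]$, since $k\mathfrak S_n$ is semisimple and $V_\lambda$ is self-dual. $\square$

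Let $T$ be the direct sum of the simple objects of $\mathcal Z$, one from each isomorphism class. Put $s=d(T)$, and fix an integer $b\ge6s$.

**4.4. Lemma.** *If $[T^{\otimes n}:\chi_q\otimes V_\lambda]\ne0$, then the diagram of $\lambda$ does not contain the $b\times b$ square.*

Proof. Suppose that it contains this square $\mu$, and let $j=b^2$. By the branching rule, $V_\mu$ occurs in the restriction of $V_\lambda$ to $\mathfrak S_j$. Restricting to $\mathrm{Br}_j$ and using 4.1 (a) and (b), we see that $\chi_q\otimes V_\mu$ occurs in $T^{\otimes j}$. So $\dim V_\mu\le s^j$, by 4.1 (c).

On the other hand, all hook lengths of $\mu$ are less than $2b$, and $j!\ge(j/3)^j$. The hook length formula gives
$$\dim V_\mu>\frac{j!}{(2b)^j}\ge\Bigl(\frac b6\Bigr)^j\ge s^j,$$
a contradiction. $\square$

If $E$ is a finite-dimensional super vector space, then $\mathfrak S_n$ acts on $E^{\otimes n}$ with the usual signs. Let $E_0=k^{b|b}$. We need two facts.

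(i) *$V_\lambda$ occurs in $E_0^{\otimes n}$ if and only if $\lambda_{b+1}\le b$.* This is the hook theorem of Berele and Regev [BR]; see also [De]. It applies to all partitions allowed by 4.4.

(ii) *$[E^{\otimes n}:V_\lambda]\le(n+1)^{(\dim E)^2}$.* Indeed, $\mathfrak S_n$ permutes a basis of words up to sign. So $\dim\operatorname{End}_{\mathfrak S_n}(E^{\otimes n})$ is at most the number of orbits on pairs of words, and this is at most $(n+1)^{(\dim E)^2}$.

For an object $Y$ and a super vector space $E$, define
$$m_n(Y,E)=\max_{q\in k^*}\,[\,Y^{\otimes n}\otimes E^{\otimes n}:\chi_q\,],\qquad g(n)=m_n(T,E_0).$$
Up to a polynomial factor, the sequence $g$ bounds all the others.

**4.5. Lemma.** *For any $Y$ and $E$, there is a constant $c$ such that $m_n(Y,E)\le(n+1)^c\,g(n)$ for all $n\ge1$.*

Proof. By repeated use of 2.2, we may replace $Y$ by the direct sum of its composition factors. Then $Y$ is a direct summand of $T\otimes k^r$, with $r=|Y|$. Hence $m_n(Y,E)\le m_n(T,E')$, where $E'=k^r\otimes E$.

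Put $c=(\dim E')^2$. Using 4.3 and (ii), then 4.4 and (i), and then 4.3 again, we get
$$[T^{\otimes n}\otimes E'^{\otimes n}:\chi_q]\le(n+1)^c\sum_\lambda[T^{\otimes n}:\chi_q\otimes V_\lambda]\le(n+1)^c\,[T^{\otimes n}\otimes E_0^{\otimes n}:\chi_q].$$
This holds for every $q$. $\square$

**4.6. Proposition.** *For every object $Y$, there is a constant $C$ such that $[Y^{\otimes n}:\chi_q]\le n^{C\log n}$ for all $n\ge2$ and all $q\in k^*$.*

Proof. Restrict along the cabling homomorphism 2.3. By 4.1 (a) and 4.5, there is a constant $c$ with
$$g(2n)\le m_n(T\otimes T,\,E_0\otimes E_0)\le(n+1)^c\,g(n)\qquad\text{for all } n\ge1.$$
Restricting along $\mathrm{Br}_{2n}\subset\mathrm{Br}_{2n+1}$ and using 4.1 (b), we also have
$$g(2n+1)\le2bs\cdot g(2n).$$
Thus there is a constant $c'$ such that $g(n)\le n^{c'}g(\lfloor n/2\rfloor)$ for all $n\ge2$. After at most $\log_2n$ steps we arrive at $g(1)=2bs$. Therefore
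$$g(n)\le2bs\cdot n^{c'\log_2n}.$$
Finally, apply 4.5 to $Y$ and $E=k$. $\square$

## 5. The Ω-growth.

We use the following facts on a finite tensor category $\mathcal C$; see [EO] and [EGNO, Chapters 4, 6 and 7].

- Projective and injective objects coincide, and the tensor product of a projective object with any object is projective.
- The Drinfeld center $\mathcal Z(\mathcal C)$ is a braided finite tensor category.
- The forgetful functor $\mathcal Z(\mathcal C)\to\mathcal C$ is exact and monoidal. It preserves $d$ and sends projective objects to projective objects.

Recall also that the $n$-th syzygy in any projective resolution of $M$ is the direct sum of $\Omega^nM$ and a projective object.

**5.1. Proposition.** *Let $\mathcal Z$ be as in Section 4, with unit object $\mathbf 1$. There is a constant $C$ such that $d(\Omega^n\mathbf 1)\le n^{C\log n}$ for all $n\ge2$.*

Proof. We may assume that $\mathbf 1$ is not projective. Since projective objects are injective, each $\Omega^n\mathbf 1$ is indecomposable and not projective.

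Let $P\to\mathbf 1$ be a projective cover, with kernel $X$. The exact sequences
$$0\to X^{\otimes(n+1)}\to P\otimes X^{\otimes n}\to X^{\otimes n}\to0$$
have projective middle terms. It follows that $X^{\otimes n}\cong\Omega^n\mathbf 1\oplus Q_n$ with $Q_n$ projective.

Apply 4.2 to the action of $\mathrm{Br}_n$ on $X^{\otimes n}$. It gives $d(\Omega^n\mathbf 1)\le[X^{\otimes n}:\chi_q]$ for some $q$, which may depend on $n$. The assertion follows from 4.6. $\square$

**5.2. Proof of Theorem 2.** Take a minimal projective resolution of the unit object of $\mathcal Z(\mathcal C)$. Apply the forgetful functor and tensor with $M$. The result is a projective resolution of $M$ in $\mathcal C$. By 5.1, its $n$-th syzygy has Frobenius–Perron dimension at most $d(M)\,n^{C\log n}$. It contains $\Omega^nM$ as a direct summand, which proves the first inequality.

The second inequality follows from
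$$\dim\operatorname{Ext}^n(M,N)\le\dim\operatorname{Hom}(\Omega^nM,N)\le|\Omega^nM|\cdot|N|.$$
If $M$ is not projective, then all $\Omega^nM$ are non-zero. Hence $\gamma(M)=1$. $\square$

**5.3. Proof of Theorem 3.** We may assume that $k$ is algebraically closed. Let $B$ be defined over $K$. The Hopf algebra $H=B\#K$ is finite-dimensional and free over $B$. So a projective resolution of $k$ over $H$ is also one over $B$. By Theorem 2, the Betti numbers $\beta_i=\dim\operatorname{Tor}^B_i(k,k)$ satisfy
$$\sum_i\beta_ix^i<\infty\qquad\text{for }0\le x<1.$$

The automorphism $\varphi$ acts on the reduced bar complex of $B$, whose terms are $(B_{>0})^{\otimes i}$. Taking traces in each internal degree $j$, we obtain
$$\frac1{h_\varphi(t)}=\sum_i(1-h_\varphi(t))^i=\sum_{j}\sum_{i\le j}(-1)^i\operatorname{tr}\bigl(\varphi\,|\operatorname{Tor}^B_i(k,k)_j\bigr)\,t^j.$$

Let $\zeta\in k$ be a root of unity of the same order as $\varphi$. All these traces lie in $\mathbb Z[\zeta]$. Under any embedding $\mathbb Q(\zeta)\to\mathbb C$, each trace has absolute value at most the dimension of the corresponding space. Since only terms with $j\ge i$ occur, the series converges absolutely for $|t|<1$. So no complex conjugate of $h_\varphi$ over $\mathbb Q$ has a root in the open unit disc.

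Write $h_\varphi(t)=\prod(1-\lambda_\nu t)$ with $\lambda_\nu\ne0$. The $\lambda_\nu$ are algebraic integers, and we have just shown that all their Galois conjugates have absolute value at most $1$. By Kronecker's theorem, they are roots of unity. $\square$

For $\varphi=1$, this is a second proof of Theorem 1 when $k$ has characteristic zero and $K$ is finite-dimensional.

## 6. Short local algebras.

**6.1. Proposition.** *Let $\mathcal C$ be as in Theorem 2. If a block of $\mathcal C$ is the module category of a short local algebra $A$, then $A$ has Hilbert type $(0,0)$, $(1,0)$, $(1,1)$ or $(2,1)$.*

Proof. The algebra $A$ is self-injective, so its socle is simple. If $a=0$, this gives $e\le1$. Otherwise $a=1$. If in addition $e\ge3$, then Theorem 7 of [RZ] shows that the simple module has Ω-growth at least $\frac12(e+\sqrt{e^2-4}\,)>1$. This contradicts Theorem 2. $\square$

**6.2. Remark.** *Theorem 1 fails for Nichols algebras of arbitrary braided vector spaces.* For every $e\ge3$, Gurevich [Gu] constructed Hecke symmetries on an $e$-dimensional complex vector space whose quantum exterior algebra has Hilbert series $1+et+t^2$.

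These algebras are Nichols algebras, and they are short local algebras of Hilbert type $(e,1)$. Their Hilbert series is not a product of cyclotomic polynomials. By Theorem 7 of [RZ], their Betti numbers grow exponentially. Thus it is not enough to have a braiding. Our proofs also use that there are only finitely many simple objects: in 3.3 to form the determinant $\Delta$, and in Section 4 to form the object $T$.
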